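\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[width=5.8in,height=8.8in,centering]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\FF}{\mathbb F}
\newcommand{\HH}{\mathbb H}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\PSL}{\operatorname{PSL}}
\newcommand{\PGL}{\operatorname{PGL}}
\newcommand{\cS}{\mathcal S}
\newcommand{\cK}{\mathcal K}
\newcommand{\cT}{\mathcal T}
\newcommand{\cL}{\mathcal L}
\newcommand{\cB}{\mathcal B}
\newcommand{\cX}{\mathcal X}
\newcommand{\fm}{\mathfrak m}
\newcommand{\eps}{\varepsilon}
\renewcommand{\Im}{\operatorname{Im}}

\title[Prime components of Apollonian packings]{The prime components of an Apollonian packing are small and almost complete}
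\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A prime component of an integral Apollonian circle packing is a maximal tangency-connected set of circles of odd prime curvature. We prove that every prime component contains almost every admissible prime, and that the circles tangent to it contain almost every admissible integer. Yet together they include only $X^{1+o(1)}$ of the roughly $X^{1.3057}$ circles of curvature at most $X$. This proves the growth conjecture of Friedlander, Fuchs, Harris, Hsu, Rickards, Sanden, Schindler and Stange, and the density-one form of their local-global conjecture.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Take a bounded Apollonian circle packing whose curvatures are integers with no common factor, and stand on a circle whose curvature is an odd prime. We call this a \emph{prime circle}. You may step to any tangent circle, provided that it too is prime. The circles you can reach form a \emph{prime component}. Adding every circle tangent to one of them gives a \emph{thickened prime component}. Sarnak \cite{Sa} observed that the walk need never end. How much of the packing does it see?

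Recall first what there is to see. The packing has asymptotically $cX^\delta$ circles of curvature at most $X$, where $\delta=1.3056\ldots$ \cite{KO}. An integer is \emph{admissible} if it is congruent modulo $24$ to a curvature, and there are no other congruence obstructions \cite{Fu}. Bourgain and Fuchs \cite{BF} showed that a positive proportion of the integers are curvatures, and Bourgain \cite{B1} did the same for the primes. Bourgain and Kontorovich \cite{BK} proved that all but $O(X^{1-\eta})$ of the admissible integers up to $X$ occur. Haag, Kertzer, Rickards and Stange \cite{HKRS} found that the exceptions can be infinite in number.

Much less is known about a prime component, which is not the orbit of a group. The systematic study is due to Friedlander, Fuchs, Harris, Hsu, Rickards, Sanden, Schindler and Stange \cite{FFH}. They conjecture that a prime component has all but finitely many of the packing's prime curvatures, and that its thickening has all but finitely many of its curvatures. They ask whether even a positive density is attained. The known lower bounds for the number of distinct curvatures up to $X$ are $X/(\log X)^{3/2}$ for the component \cite{FHRSS} and $X/(\log\log X)^{1/2}$ for the thickening \cite[Theorem 1.0.3]{FFH}. They also ask how many circles these sets contain, and conjecture that the counts grow faster than $\pi(X)$ and $X$ respectively \cite[Conjecture 1.3.1]{FFH}.

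Our main theorem has two parts. The first says that three steps reach almost everything.

\begin{theorem}[Main Theorem, First Part]\label{thm:first}
Fix a prime circle $C_*$ and an integer $k\ge1$. Call $n$ \emph{reached} if at least $k$ circles of curvature $n$ are joined to $C_*$ by a chain of at most three tangencies whose intermediate circles are prime. Then all but $o(X)$ of the admissible integers up to $X$ are reached, and all but $o(X/\log X)$ of the admissible primes up to $X$ are reached.
\end{theorem}

The second says that, however long the walk, it sees very few circles.

\begin{theorem}[Main Theorem, Second Part]\label{thm:second}
Fix $r\ge1$. Let $\cK$ be a tangency-connected set of circles whose curvatures each have at most $r$ prime factors. For every $\eps>0$, the number of circles of curvature at most $X$ which belong to $\cK$ or touch a member of $\cK$ is $O_{\cK,\eps}(X^{1+\eps})$.
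\end{theorem}

Write $A(X)$ and $\pi_A(X)$ for the numbers of admissible integers and admissible primes in $[1,X]$. Their orders of magnitude are $X$ and $\pi(X)$.

\begin{corollary}
Every prime component has the following counts up to $X$.
\begin{center}
\begin{tabular}{l|l|l}
 & prime component & its thickening\\ \hline\hline
distinct curvatures & $\sim\pi_A(X)$ & $\sim A(X)$\\ \hline
circles & $X^{1+o(1)}$ & $X^{1+o(1)}$\\ \hline
circles per distinct curvature & $\to\infty$ & $\to\infty$
\end{tabular}
\end{center}
\end{corollary}

The first row is the density-one form of the local-global conjecture of \cite{FFH}, and the last row is their growth conjecture. We do not prove that the exceptions are finite in number.

The First Part follows the plan of Bourgain and Fuchs: we take a second moment over the circles two steps from a fixed one. As in \cite{BK}, Kloosterman's method controls the correlations. The difficulty noted in \cite{FFH} is a shortage of primes at the intermediate step, where the distinct prime curvatures have a convergent sum of reciprocals. Counted with multiplicity, however, the sum diverges. We must then show that circles of equal curvature behave almost independently. For this we use Stange's description of circles as lattices \cite{St}, in which tangent circles share a vector.

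The Second Part is a relative of the Gaussian moat problem, recently settled in \cite{OAI} by a different method. We show that if the paths inside $\cK$ had growth exponent greater than $1$, then they would mix modulo $q$ too well to keep avoiding multiples of the primes dividing $q$. The mixing comes from the method of Bourgain and Gamburd \cite{BG}, in the square-free setting of \cite{BGS} and \cite{Va}.

Throughout, $\ell$ and $p$ are primes, $\chi$ is the nontrivial character modulo $4$, $e(x)=e^{2\pi ix}$, and $\eps$ is an arbitrarily small positive number.

\section{Courts and their lattices}

\subsection{The lattice of a circle}
The \emph{neighbours} of a circle are the circles of the packing tangent to it; Stange calls them its court. The following lemma is Sarnak's observation \cite{Sa}, written in the language of \cite[Section 3]{St}. A \emph{superbasis} of a lattice is a triple $\pm\beta,\pm\beta',\pm(\beta+\beta')$ in which $\beta,\beta'$ is a basis.

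\begin{lemma}\label{lem:lattice}
Let $C$ have curvature $a$. There is a lattice $\Lambda_C\subset\ZZ[i]$ of index $|a|$, generating the unit ideal, whose primitive vectors $\pm\alpha$ are in bijection with the neighbours of $C$. The neighbour attached to $\alpha$ has curvature $|\alpha|^2-a$, and superbases correspond to Descartes quadruples containing $C$. If $C$ is the neighbour of $C_0$ attached to $\alpha_C\in\Lambda_{C_0}$, then $\Lambda_C$ may be chosen to contain $\alpha_C$.
\end{lemma}

\begin{proof}
Let $(a,b,c,d)$ be a quadruple containing $C$, and let $f$ be the binary quadratic form with values $a+b,a+c,a+d$ at $(1,0),(0,1),(1,1)$. By \cite{Sa} and \cite[Section 3.3]{St}, the neighbours correspond to coprime pairs $\pm(x,y)$ and have curvatures $f(x,y)-a$, and superbases correspond to quadruples. The form is primitive of discriminant $-4a^2$, so it is the normalized norm form of an invertible ideal of $\ZZ[ai]$. The extension of this ideal to $\ZZ[i]$ is principal, and dividing by a generator gives $\Lambda_C$.

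For the last claim, let $C_0$ have curvature $a_0$. Complete $\alpha=\alpha_C$ to a basis $\alpha,\beta$ of $\Lambda_{C_0}$ with $\Im(\alpha\bar\beta)=a_0$. This gives a quadruple $(a_0,a,c,d)$ with $c=|\beta|^2-a_0$ and $d=|\alpha+\beta|^2-a_0$. For $\beta'=\beta+i\alpha$ one computes
\[
|\alpha|^2=a+a_0,\qquad|\beta'|^2=a+c,\qquad|\alpha+\beta'|^2=a+d.
\]
So we may take $\Lambda_C=\ZZ\alpha+\ZZ\beta'$.
\end{proof}

If $a$ is prime, then $\Lambda_C=\ZZ\beta+a\ZZ[i]$ for some $\beta$ invertible modulo $a$. If $C$ and $C_0$ have distinct prime curvatures, we always take
\begin{equation}\label{eq:shared}
\Lambda_C=\ZZ\alpha_C+a\ZZ[i],\qquad|\alpha_C|^2=a+a_0.
\end{equation}

A plane lattice of covolume $a$ has $O(1+R/a)$ primitive vectors with $|\alpha|^2\le R$. In particular, a circle of positive curvature has $O(1)$ neighbours of smaller curvature.

\subsection{Congruences}
The next facts are well known; compare \cite{HKRS}.

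\begin{lemma}\label{lem:local}
The curvatures prime to $3$ are all congruent modulo $3$, and every circle has a neighbour of this kind. Tangent odd curvatures have sum $2$ modulo $8$. If $a,a'$ are tangent odd curvatures and $n$ is admissible, then $n+a$ or $n+a'$ is $1$, $2$ or $5$ modulo $8$.
\end{lemma}

\begin{proof}
By Descartes' relation modulo $3$, a primitive quadruple has two or three nonzero entries, and they are equal. Adjacent quadruples share one of them. This gives the first sentence.

If $a$ is odd, the primitive vectors of $\Lambda_C$ are not divisible by $2$, so their norms are $1$, $2$ or $5$ modulo $8$. This gives the second sentence. Every quadruple has two odd entries \cite{GLMWY}, so the odd circles are connected, and every odd curvature is congruent to $a$ or $a'$ modulo $8$. Finally, every circle has an odd neighbour.
\end{proof}

\subsection{A sieve}
From now on $w$ exceeds a large absolute constant, and
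\[
U=\prod_{2<\ell\le w}\ell,\qquad P(z)=\prod_{w<\ell<z}\ell.
\]
We use the fundamental lemma in the following form \cite[Lemma 6.3]{IK}.

\begin{lemma}\label{lem:sieve}
Let $s\ge1$ and $D\ge z^s$. There are weights $|\lambda_d|\le1$, supported on divisors $d\le D$ of $P(z)$, such that $\nu(n)=\sum_{d\mid n}\lambda_d$ is nonnegative and equals $1$ when $(n,P(z))=1$. For every multiplicative $g$ with $0\le g(\ell)\le\ell^{-1}+O(\ell^{-2})$,
\[
\sum_d\lambda_dg(d)=(1+O(e^{-s}))\prod_{\ell\mid P(z)}(1-g(\ell)).
\]
\end{lemma}

\section{The primes of one court}

We begin by counting the prime neighbours of one circle with multiplicity. This is a version of the problem of Hooley \cite{Ho} and Linnik \cite{Li}, and we need two known results.

The first is a special case of \cite[Theorem 2.1]{ABL}. Fix $a_0\ne0$, a modulus $m$, integers $b,c$ prime to $m$, and $A>0$. Then, uniformly for $Q\le x^{1/2}$,
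\begin{equation}\label{eq:ABL}
\sum_{\substack{d\le Q,\ (d,a_0)=1\\ d\equiv c\ (m)}}\Bigg(\sum_{\substack{n\le x,\ n\equiv b\ (m)\\ n\equiv-a_0\ (d)}}\Lambda(n)-\frac{x}{\varphi(dm)}\Bigg)\ll\frac{x}{(\log x)^A}.
\end{equation}
The second follows from \cite[Theorem 3]{NT}. If $f$ is multiplicative, nonnegative and bounded by the divisor function, then
\begin{equation}\label{eq:NT}
\sum_{p\le X}f(p+a_0)\ll_{a_0}\frac{X}{(\log X)^2}\exp\sum_{\ell\le X}\frac{f(\ell)}{\ell}.
\end{equation}
Petridis and Risager \cite{PR} make a similar use of \eqref{eq:NT}.

\begin{proposition}\label{prop:primes}
Let $C_0$ be a prime circle of curvature $a_0\le w$. Let $\alpha_1\in\Lambda_{C_0}$ be such that $|\alpha_1|^2$ and $|\alpha_1|^2-a_0$ are prime to $U$. Let $\cS(X)$ be the set of prime neighbours of $C_0$ of curvature at most $X$ which are attached to a vector $\alpha\equiv\alpha_1\pmod U$. For $X$ large in terms of $w$,
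\[
|\cS(X)|\asymp\frac{X}{U\varphi(U)\log X}.
\]
If $k\le X^{1/100}$ is square-free and prime to $2U$, then the proportion of $\cS(X)$ with curvature in any one class modulo $k$ is $O(2^{\omega(k)}/\varphi(k))$. The implied constants are absolute.
\end{proposition}

\begin{proof}
Every $\alpha\equiv\alpha_1\pmod U$ lies in $\Lambda_{C_0}$, because $a_0\mid U$. All curvatures in $\cS(X)$ lie in the class $a_*$ modulo $8U$ given by
\begin{equation}\label{eq:astar}
a_*\equiv|\alpha_1|^2-a_0\pmod U,\qquad a_*\equiv2-a_0\pmod 8.
\end{equation}
Let $\mathcal N$ count all $\alpha\equiv\alpha_1\pmod U$, primitive or not, for which $|\alpha|^2-a_0$ is a prime $p\le X$ in this class. We claim that
\begin{equation}\label{eq:N}
\mathcal N\sim\frac{\pi}{2}\,\frac{X}{U\varphi(U)\log X}\,E,\qquad E=\prod_{\ell>w}\Big(1+\frac{\chi(\ell)}{\ell(\ell-1)}\Big).
\end{equation}
Detect the congruence with the characters $\vartheta$ of $(\ZZ[i]/U)^\times$, a group of order $U\varphi(U)\prod_{\ell\mid U}(1-\chi(\ell)/\ell)$. We must sum $r_\vartheta(p+a_0)$ over $p$, where $r_\vartheta(m)=\sum_{|\alpha|^2=m}\vartheta(\alpha)$.

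Suppose that $\vartheta$ does not factor through the norm. If $\vartheta(i)\ne1$, then $r_\vartheta=0$. Otherwise $|r_\vartheta|/4$ is multiplicative. It vanishes at inert primes, and equals $|1+\vartheta'(\varpi)|$ at a split prime $\ell=\varpi\bar\varpi>w$, where $\vartheta'(x)=\vartheta(x/\bar x)$. Every class of norm one has the form $x/\bar x$, so $\vartheta'$ is nontrivial. By Hecke's prime ideal theorem, $|r_\vartheta(\ell)|/4$ has mean less than $1$ over the primes. So \eqref{eq:NT} shows that $\vartheta$ contributes $o(X/\log X)$.

Each of the remaining $\varphi(U)$ characters contributes $\sum_pr(p+a_0)$, where $r$ counts representations as a sum of two squares. Here $m=(p+a_0)/2$ is $1$ modulo $4$ and prime to $U$. Unless $m$ is a square,
\[
r(p+a_0)=8\sum_{d\mid m,\ d<\sqrt m}\chi(d).
\]
Cut the range of $p$ into intervals $(x,x+x(\log X)^{-3}]$, and in each replace $\sqrt m$ by $\sqrt{x/2}$. Trivial estimates bound the total cost by $O(X(\log X)^{-2})$. Now \eqref{eq:ABL}, with modulus $8U$, gives
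\[
\sum_pr(p+a_0)\sim\frac{8X}{\varphi(8U)\log X}\sum_{(d,2U)=1}\frac{\chi(d)}{\varphi(d)}
=\frac{2X}{\varphi(U)\log X}\cdot\frac\pi4E\prod_{\ell\mid U}\Big(1-\frac{\chi(\ell)}\ell\Big).
\]
This proves \eqref{eq:N}.

Next, confine $\alpha$ to one class modulo $k$ as well. Apply Lemma \ref{lem:sieve} with $z=D=X^{1/100}$. The density is $g(\ell)=(1-\chi(\ell)/\ell)/\ell$ for $\ell\nmid k$, we omit the primes dividing $k$, and the lattice point errors total $O(D^3\sqrt X)$. The number of such $\alpha$ is therefore
\begin{equation}\label{eq:upper}
\ll\frac1{k\varphi(k)}\cdot\frac{X}{U\varphi(U)\log X}.
\end{equation}
An imprimitive $\alpha$ counted by $\mathcal N$ is divisible by a prime $\ell>w$. Use \eqref{eq:upper} for $\ell\le(\log X)^2$ and the trivial bound $O(X/\ell^2)$ for larger $\ell$. This shows that such $\alpha$ form a proportion $O(1/w)$, which gives the first assertion. The second follows from \eqref{eq:upper}, since at most $2\ell$ classes modulo $\ell$ have a given norm.
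\end{proof}

\section{Two courts compared}

Next we count the curvatures common to two courts, when the two central circles have different curvatures. Fix a smooth real function $\psi$, supported in $[1/2,5/2]$ and equal to $1$ on $[1,2]$.

Let $L$ be a coset of a sublattice of $\ZZ[i]$ of index $I$, and let $a$ be an integer. Put
\[
r_L(n)=\#\{\alpha\in L:|\alpha|^2-a=n\}.
\]
If $\alpha$ is uniformly distributed on the closure of $L$ in $\ZZ[i]\otimes\ZZ_\ell$, then $|\alpha|^2-a$ has a probability density $\rho_\ell$ on $\ZZ_\ell$. Primes denote the same objects for a second pair $L',a'$.

\begin{proposition}\label{prop:corr}
Let $0<a,a'\le N^{1/200}$ and $h=a-a'\ne0$. Suppose that $L$ and $L'$ are unions of classes modulo an even integer $M\le N$, and let $d\mid M$. Then
\[
\sum_{d\mid n}\psi(n/N)^2r_L(n)r_{L'}(n)=\frac{\pi^2N\int\psi^2}{II'}\prod_\ell\int_{d\ZZ_\ell}\rho_\ell\rho'_\ell+O(M^9|h|^{1/2}N^{3/4+\eps}).
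\]
\end{proposition}

\begin{proof}
This is Kloosterman's method, and we give the details for the sake of uniformity. The sum and the main term are additive over pairs of classes modulo $M$, and there are at most $M^4$ pairs. So it suffices to treat $L=\alpha_0+M\ZZ[i]$, $L'=\alpha_0'+M\ZZ[i]$ and $d=1$, with $M^5$ in place of $M^9$.

Write $n(\alpha)=|\alpha|^2-a$ and $S(\theta)=\sum_{\alpha\in L}\psi(n(\alpha)/N)e(\theta n(\alpha))$. Our sum is $\int_0^1S\overline{S'}$. Use the Farey dissection of order $Q=\lfloor\sqrt N\rfloor$, with $\theta=t/q+\tau/N$. The arc about $t/q$ contains $|\tau|\le N/(2qQ)$ and lies within $|\tau|\le N/(qQ)$. For $\tau$ in the fringe between these ranges, membership of the arc says that $\bar t$ lies in an interval modulo $q$. We detect this with characters $e(u\bar t/q)$, at the cost of a factor $\log N$.

By Poisson summation,
\[
S(\theta)=\frac N{M^2}\sum_{k\in\ZZ^2}e\Big(\frac{k\cdot\alpha_0}{qM}\Big)\mathcal G_q(t,k)\,J\Big(\tau,\frac{k\sqrt N}{qM}\Big),
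\]
where
\begin{align*}
\mathcal G_q(t,k)&=\frac1{q^2}\sum_{\beta\bmod q}e\Big(\frac{t\,n(\alpha_0+M\beta)+k\cdot\beta}q\Big),\\
J(\tau,v)&=\int_{\mathbb R^2}\psi(|x|^2-a/N)\,e\big(\tau(|x|^2-a/N)-v\cdot x\big)\,dx.
\end{align*}
The integral decays rapidly in $v$ when $|v|\ge8|\tau|$. Together with stationary phase, this gives $J\ll(1+|\tau|+|v|)^{-1}$, and it lets us assume $|k|,|k'|\le MN^\eps$.

Write $q=q_1q_2$, where $q_1\mid M^\infty$ and $(q_2,M)=1$, and factor
\[
B_q(k,k',u)=\sum_{(t,q)=1}\mathcal G_q(t,k)\overline{\mathcal G'_q(t,k')}\,e(u\bar t/q)
\]
accordingly. Modulo $q_1$, each Gauss sum is $O(M^2/q_1)$, and we sum over $t$ trivially. Modulo $q_2$, completing the square gives $q_2^{-2}$ times a Kloosterman sum, one of whose arguments is a unit multiple of $h$. Weil's bound yields
\begin{equation}\label{eq:weil}
B_q(k,k',u)\ll M^4|h|^{1/2}q_1^{1/2}q^{-3/2+\eps}.
\end{equation}

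The integral of $|JJ'|$ is $O(qMN^{-1/2}\log N)$ in each of three cases: over the arc when $(k,k')\ne0$; over the fringe, for any $k,k'$; and over $|\tau|>N/(2qQ)$ when $k=k'=0$. These errors total
\[
\ll M^5|h|^{1/2}N^{1/2+\eps}\sum_{q\le Q}(q_1/q)^{1/2}\ll M^5|h|^{1/2}N^{3/4+\eps}.
\]
What remains is
\[
\frac N{M^4}\sum_{q\le Q}B_q(0,0,0)\int_{\mathbb R}J(\tau,0)\overline{J'(\tau,0)}\,d\tau .
\]
The integral is $\pi^2\int\psi^2$ by Plancherel's theorem. By \eqref{eq:weil} we may extend the sum to all $q$ with the same error. The numbers $\mathcal G_{\ell^j}(t,0)$ are the Fourier coefficients of $\rho_\ell$. So, by multiplicativity and Parseval's identity, the completed sum is $\prod_\ell\int\rho_\ell\rho'_\ell$.
\end{proof}

\section{Proof of the Main Theorem, First Part}

Fix large parameters $s$, $w$ and $K$, and let $N\to\infty$. Implied constants are absolute once $N$ is large enough, except in bounds containing $N^\eps$. Put
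\[
W=8U,\qquad y=N^{1/(200K)},\qquad Y=D=N^{1/200},\qquad\eps_0=e^{-s}+w^{-1/2}.
\]
We treat integers and primes together, taking $z=1$ for integers and $z=D^{1/s}$ for primes. Let $\nu$ be the weight of Lemma \ref{lem:sieve}, and note that $\nu(n)\ll N^\eps$ for $1\le n\le3N$.

\subsection{Choosing the intermediate circles}
The circle $C_*$ has a prime neighbour \cite{FHRSS}. Fix one, and take $w$ larger than both curvatures. Let $n_0$ be an admissible class modulo $W$. By Lemma \ref{lem:local}, one of these two circles, say $C_0$ of curvature $a_0$, satisfies
\[
n_0+2-a_0\equiv1,\ 2\text{ or }5\pmod8.
\]

Choose $\alpha_1\in\Lambda_{C_0}$ so that $|\alpha_1|^2\not\equiv0,\ a_0,\ a_0-n_0\pmod\ell$ for every $\ell\mid U$. This can be done one prime at a time. For $\ell=3$, take the vector of a neighbour whose curvature is prime to $3$, and use Lemma \ref{lem:local}. For $\ell\ge5$ different from $a_0$, the norm takes all $\ell$ values. For $\ell=a_0\ge5$, it takes $(\ell-1)/2\ge2$ nonzero values, of which at most one is forbidden.

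With $a_*$ as in \eqref{eq:astar}, we can now choose $\alpha_2\in\ZZ[i]$, divisible by no prime $\ell\le w$, such that $|\alpha_2|^2\equiv n_0+a_*\pmod W$.

Let $\cS=\cS(Y)\smallsetminus\cS(y)$. We write $a$ and $a'$ for the curvatures of $C,C'\in\cS$. Proposition \ref{prop:primes} and partial summation give
\begin{equation}\label{eq:mass}
\fm:=\sum_{C\in\cS}\frac1a\asymp\frac{\log K}{U\varphi(U)}.
\end{equation}

Put $\Theta(h)=\prod_{\ell\mid h,\ \ell>w}(1+\ell^{-1/2})$. For every integer $|b|\le Y$ we have
\begin{equation}\label{eq:theta}
\sum_{C\in\cS,\ a\ne b}\frac{\Theta(a-b)}a\le(1+O(w^{-1/2}))\,\fm.
\end{equation}
To see this, expand $\Theta(a-b)$ as a sum of $k^{-1/2}$ over square-free divisors $k$ prime to $2U$. By Proposition \ref{prop:primes}, the terms with $1<k\le y^{1/100}$ contribute $\ll\fm\sum_k2^{\omega(k)}k^{-1/2}/\varphi(k)\ll\fm w^{-1/2}$. The larger divisors contribute $o(\fm)$, by the divisor bound.

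For $C\in\cS$, let $L_C=\{\alpha\in\Lambda_C:\alpha\equiv\alpha_2\pmod{4U}\}$. This is a coset of index $16U^2a$. Put $r_C=r_{L_C}$ and $R=\sum_{C\in\cS}r_C$. These functions are supported on $n\equiv n_0\pmod W$. Finally, define
\begin{gather*}
\langle f\rangle=\sum_{n\equiv n_0\ (W)}\nu(n)\psi(n/N)^2f(n),\\
\mathcal V=\prod_{\ell\mid P(z)}\Big(1-\frac1\ell\Big),\qquad Z=\frac{N\mathcal V}W\int\psi^2,\qquad\mu=\frac{\pi\fm}{2U}.
\end{gather*}
We will show that $R$ is usually close to $\mu$.

\subsection{Local densities and first moments}
The densities $\rho_\ell$ attached to $L_C$ are as follows.
\begin{enumerate}
\item If $\ell\le w$, then $\rho_\ell$ is uniform on $n_0+W\ZZ_\ell$, by Hensel's lemma.
\item If $\ell>w$ and $\ell\ne a$, then $\rho_\ell(n)=(1-\chi(\ell)/\ell)\sum_{j=0}^{v_\ell(n+a)}\chi(\ell)^j$.
\item If $\ell=a$, then $\ell\ZZ_\ell$ has mass $1/\ell$, and the remaining mass is uniform on one square class of units. In particular $\rho_\ell\le2$ on the units.
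\end{enumerate}
So for $\ell>w$, the condition $\ell\mid n$ has probability $\ell^{-1}+O(\ell^{-2})$. Open $\nu$, count lattice points in residue classes, and apply Lemma \ref{lem:sieve}. This gives
\begin{equation}\label{eq:firstmom}
\langle1\rangle=(1+O(\eps_0))Z,\qquad\langle R\rangle=(1+O(\eps_0))\mu Z.
\end{equation}
The lattice point errors, here and in the next estimate, are $O(N^{3/5})$ for each $C$.

Let $\gamma\in\ZZ[i]$ be prime to $2U$, with $|\gamma|\le a^{1/4}$. Let $r_C^\gamma$ count only the vectors divisible by $\gamma$. The index is multiplied by $|\gamma|^2$. A prime dividing $|\gamma|^2$ never divides $n$, and removing these primes from the sieve costs a factor $O(|\gamma|^{1/2})$. Hence
\begin{equation}\label{eq:gamma}
\langle r_C^\gamma\rangle\ll|\gamma|^{-3/2}\frac Z{Ua}.
\end{equation}

\subsection{Circles of different curvature}
Let $h=a-a'\ne0$. For $\ell>w$, the formulas above give
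\[
\int_{\ZZ_\ell}\rho_\ell\rho'_\ell=\begin{cases}1-\ell^{-2},&\ell\nmid aa'h,\\ 1+O(\ell^{-1}),&\ell\mid aa'h,\end{cases}
\qquad\int_{\ell\ZZ_\ell}\rho_\ell\rho'_\ell=\ell^{-1}+O(\ell^{-2}).
\]
The primes $\ell\le w$ together contribute the factor $W$. Open $\nu$ and apply Proposition \ref{prop:corr} with $M=4Uaa'd$. The errors, summed over $d\le D$, are $O(N^{9/10})$, while $Z/(aa')\ge N^{49/50}$. Lemma \ref{lem:sieve} then gives
\[
\langle r_Cr_{C'}\rangle\le(1+O(\eps_0))\Big(\frac\pi{2U}\Big)^2\frac{\Theta(h)}{aa'}Z.
\]
By \eqref{eq:theta},
\begin{equation}\label{eq:off}
\sum_{a\ne a'}\langle r_Cr_{C'}\rangle\le(1+O(\eps_0))\mu^2Z.
\end{equation}

\subsection{Circles of equal curvature}
This is where the shared vector in \eqref{eq:shared} is needed. It shows that a simple relation between the courts of $C$ and $C'$ must come from a factorization of $\alpha_C$.

\begin{lemma}\label{lem:equal}
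We have $\sum_{a=a'}\langle r_Cr_{C'}\rangle\ll\mu Z$, where the sum includes the terms $C=C'$.
\end{lemma}

\begin{proof}
We are counting, with weights, tuples $(C,C',\alpha,\alpha')$ such that
\[
\alpha\in L_C,\qquad\alpha'\in L_{C'},\qquad|\alpha|^2=|\alpha'|^2\le3N,\qquad|\alpha_C|=|\alpha_{C'}|.
\]
The divisor bound leaves $O(N^\eps)$ choices of $C'$ given $C$, and of $\alpha'$ given $\alpha$. So for each pair $C,C'$ we may discard $O(Na^{-3/2}\log N)$ vectors $\alpha$, at a total cost of $O(N^{1+\eps}y^{-1/2}\fm)=o(\mu Z)$. First discard those divisible by $a$. The remaining $\alpha$ and $\alpha'$ are invertible modulo $a$.

By unique factorization we may write
\[
\frac{\alpha'}\alpha=u\frac{\bar\gamma}\gamma,\qquad\frac{\alpha_C}{\alpha_{C'}}=u'\frac\eta{\bar\eta},
\]
where $u,u'$ are units and $(\gamma,\bar\gamma)=(\eta,\bar\eta)=1$. Then $\gamma\mid\alpha$ and $\eta\mid\alpha_C$. If $\alpha=\gamma\beta$, then $\overline{\alpha'}/\alpha=\bar u\bar\beta/\beta$. So, after conjugating both $\alpha'$ and $\alpha_{C'}$ if necessary, we may assume that $|\gamma|^2\le|\alpha|\le2\sqrt N$. The argument below is the same in the conjugated case.

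By \eqref{eq:shared}, $\alpha\equiv t\alpha_C$ and $\alpha'\equiv t'\alpha_{C'}$ modulo $a$, for integers $t,t'$ prime to $a$. Comparing norms gives $t'\equiv\pm t$. Substituting into $\alpha'\gamma=u\alpha\bar\gamma$, we find
\begin{equation}\label{eq:twin}
\bar\eta\gamma\equiv u''\eta\bar\gamma\pmod a
\end{equation}
for some unit $u''$.

Suppose that $|\gamma|>a^{1/4}$. For fixed $C,C'$, condition \eqref{eq:twin} places $\gamma$ in one of four lattices of index $a$, and $\gamma$ is primitive. So there are $O(1+H/a)$ choices with $|\gamma|^2\asymp H$. Each has $O(N/(aH)+\sqrt{N/H})$ multiples in $\Lambda_C$ of norm at most $3N$. Summing over dyadic $H$ between $\sqrt a$ and $2\sqrt N$ gives $O(Na^{-3/2}\log N)$ vectors $\alpha$, which we discard.

If $|\gamma|\le a^{1/4}$, both sides of \eqref{eq:twin} have absolute value less than $a/2$, so they are equal. Hence $\gamma$ and $\eta$ are associates. Thus $\gamma$ divides $\alpha_C$ and is prime to $2U$. Moreover $(C,\alpha,\gamma)$ determines $(C',\alpha')$ up to $O(1)$ choices. The sum of $|\gamma|^{-3/2}$ over these divisors of $\alpha_C$ is $O(\Theta(a+a_0))$. By \eqref{eq:gamma} and \eqref{eq:theta}, the remaining tuples contribute
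\[
\ll\frac ZU\sum_{C\in\cS}\frac{\Theta(a+a_0)}a\ll\mu Z.\qedhere
\]
\end{proof}

\subsection{From vectors to circles}
Combining \eqref{eq:firstmom}, \eqref{eq:off} and Lemma \ref{lem:equal}, we obtain
\begin{equation}\label{eq:var}
\langle(R-\mu)^2\rangle\ll(\eps_0+\mu^{-1})\mu^2Z.
\end{equation}

Only primitive vectors give circles. Let $R^\flat$ be the part of $R$ coming from vectors imprimitive in $\Lambda_C$. Such a vector lies in $\ell\Lambda_C$ for some $\ell>w$. For $\ell\le a^{1/4}$, use \eqref{eq:gamma} with $\gamma=\ell$. The larger primes account for $O(Na^{-5/4})$ vectors in all. Therefore
\begin{equation}\label{eq:flat}
\langle R^\flat\rangle\ll w^{-1/2}\mu Z.
\end{equation}

Given $s$, take $w\ge s^4$. Then use \eqref{eq:mass} to choose $K$ so that $\mu\ge s^2$. Consider the integers $n\in[N,2N]$ which are congruent to $n_0$ and prime to $P(z)$. By \eqref{eq:var} and \eqref{eq:flat}, all but $O(Z/s^2)$ of them satisfy $R(n)-R^\flat(n)\ge\mu/4$.

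A circle of curvature $n$ has only $O(1)$ neighbours in $\cS$, as these have smaller curvature. So each such $n$ is the curvature of $\gg s^2$ distinct circles tangent to members of $\cS$. Once $s$ is large in terms of $k$, this means that $n$ is reached.

For integers, we have $\mathcal V=1$ and at most $W$ classes $n_0$. The number of exceptions in $[N,2N]$ is therefore $O(N/s^2)$. For primes, there are at most $\varphi(W)$ classes. By Mertens' theorem the number of exceptions is
\[
\ll\frac{\varphi(W)}W\cdot\frac{\mathcal VN}{s^2}\ll\frac N{s^2\log z}\ll\frac N{s\log N}.
\]
Since $s$ is arbitrary, summing over dyadic ranges proves Theorem \ref{thm:first}.\qed

\section{Large sets expand}

We now turn to the Second Part. The paths in a prime component have no evident algebraic structure, so we need an expansion estimate that depends only on the size of a set. For estimates of this kind modulo a prime, see Bourgain \cite{B2}.

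Let $\Gamma=\SL_2(\ZZ[i])$ and $G_q=\SL_2(\ZZ[i]/q)$. In this section and the next, $q$ is a product of distinct primes congruent to $19$ modulo $20$. Thus $G_q=\prod_{p\mid q}\SL_2(\FF_{p^2})$.

We will use Varj\'u's flattening theorem \cite[Theorem 3]{Va}, whose hypotheses are verified for these groups in that paper. It says that for each $\eps_1>0$ there is $\delta_1>0$, independent of $q$, with the following property. If a probability measure $\mu$ on $G_q$ satisfies $\|\mu\|_2>|G_q|^{-1/2+\eps_1}$, and $\mu(gH)<[G_q:H]^{-\eps_1}$ for all cosets of proper subgroups, then
\begin{equation}\label{eq:varju}
\|\mu*\mu\|_2<\|\mu\|_2^{1+\delta_1}.
\end{equation}

\begin{proposition}\label{prop:expand}
For every $\eta>0$ there is $c>0$ such that the following holds for all large $T$. Let $A\subset\Gamma$ consist of matrices of operator norm at most $\sqrt T$. Suppose that every prime factor of $q$ is large in terms of $T$. Then every nontrivial irreducible unitary representation $\Pi$ of $G_q$ satisfies
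\[
\Big\|\sum_{g\in A}\Pi(g)\Big\|\le T^{1+\eta}+|A|T^{-c}.
\]
\end{proposition}

\begin{proof}
We may assume that $|A|\ge T^{1+\eta}$. Replacing $q$ by a divisor, we may also assume that $\Pi$ is nontrivial on every factor of $G_q$. Let $\mu$ be the law of $g_1g_2^{-1}$, where $g_1,g_2$ are independent and uniform in $A$.

\emph{Step 1: subgroups of $\Gamma$.} Let $\Delta<\Gamma$ fail to be Zariski dense in the real algebraic group $\SL_2(\mathbb C)$. We claim that
\begin{equation}\label{eq:escape}
\mu^{*k}(\Delta)\le T^{-\eta k}\qquad(k\ge1).
\end{equation}
The group $\Delta$ preserves a point, a geodesic, a plane or a horosphere of $\HH^3$. In each case there is a positive $\Delta$-invariant eigenfunction $f$ of the Laplacian with eigenvalue $1$. For a point, take $t/\sinh t$, where $t$ is the distance to it. For a geodesic, integrate that function along the geodesic. For a plane, take $1/\cosh t$. For a horosphere, take the height function.

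The mean of $f$ over a sphere of radius $t$ about $x$ is $f(x)\,t/\sinh t$. So the integral of $f$ over a unit ball about $x$ is a constant multiple of $f(x)$, and its integral over the ball of radius $1+\log T$ is $O(T\log T)f(x)$. Let $j\in\HH^3$ be the standard base point, so that $e^{d(j,gj)}=\|g\|^2$. The unit balls about the points of $\Gamma j$ have bounded overlap. Hence
\[
\sum_{g\in A\cup A^{-1}}f(\gamma gj)\ll(T\log T)f(\gamma j)\qquad(\gamma\in\Gamma),
\]
with an absolute constant. By Schur's test, $\sum_{g\in A}g$ has norm $O(T\log T)$ on $\ell^2(\Delta\backslash\Gamma)$. So $\mu$ has norm at most $T^{-\eta}$ there, and \eqref{eq:escape} follows.

\emph{Step 2: subgroups of $G_q$.} Let $H<G_q$ be proper. Let $q_H$ be the product of the primes $p\mid q$ at which its projection $H_p$ is proper. We use Dickson's classification, together with the fact that $5$ is a square modulo $p$. It shows that a proper $H_p$ lies in a Borel subgroup, or in the normalizer of a torus, or has projective image conjugate into $\PGL_2(\FF_p)$.

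In particular, no proper $H_p$ has a composition factor $\PSL_2(\FF_{p'^2})$ with $p'\mid q$. By Goursat's lemma, $H$ contains every factor onto which it projects. Hence $[G_q:H]\le q_H^6$.

Let $\rho:\Gamma\to\operatorname{GL}_4(\ZZ)$ be the action on Hermitian matrices. In each of Dickson's three cases $\rho(H_p)$ is not absolutely irreducible, so it spans a proper subspace of $M_4(\FF_p)$. Put $\kappa=1/300$, and let
\[
\Sigma=\{g\in\Gamma:\|g\|^2\le q_H^\kappa,\ g\bmod q\in H\}.
\]
Suppose that $\langle\Sigma\rangle$ were Zariski dense. By Burnside's theorem, $\rho(\Sigma)$ would generate $M_4(\mathbb Q)$ as an algebra. Then some sixteen products, each of at most sixteen of its elements, would form a basis. The determinant of this basis would be a nonzero integer of size $O(q_H^{256\kappa})$ divisible by $q_H$. This is impossible, so \eqref{eq:escape} applies to $\langle\Sigma\rangle$.

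Take $k=\lfloor\kappa\log q_H/(4\log T)\rfloor$, which is positive because the primes are large. The support of $\mu^{*2k}$ meets the preimage of $H$ only in $\Sigma$. Since $\mu$ is symmetric,
\[
\mu^{*k}(gH)\le\mu^{*2k}(H)^{1/2}\le T^{-\eta k}\le[G_q:H]^{-\eta\kappa/48}.
\]
Further convolution preserves this bound. Put $\eps_1=\min(\eta\kappa/50,1/20)$ and $m_0=\lceil\log q/\log T\rceil$. We have shown that $\mu^{*m}(gH)<[G_q:H]^{-\eps_1}$ for all $m\ge m_0$ and all proper $H$.

\emph{Step 3: flattening.} Taking $H$ trivial gives $\|\mu^{*m_0}\|_2\le|G_q|^{-\eps_1/2}$. After $O_\eta(1)$ applications of \eqref{eq:varju}, we reach $m\ll_\eta\log q/\log T$ with $\|\mu^{*m}\|_2\le|G_q|^{-1/2+\eps_1}$. Also $\dim\Pi\ge\prod_{p\mid q}(p^2-1)/2\ge|G_q|^{1/4}$. By Plancherel's theorem,
\[
\|\Pi(\mu)\|^{2m}\le\frac{|G_q|\,\|\mu^{*m}\|_2^2}{\dim\Pi}\le|G_q|^{-3/20}\le q^{-1/2}.
\]
So $\|\Pi(\mu)\|\le T^{-2c}$ for some $c=c(\eta)>0$. This finishes the proof, because $\|\Pi(\mu)\|$ is the square of the norm of $|A|^{-1}\sum_{g\in A}\Pi(g)$.
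\end{proof}

\section{Proof of the Main Theorem, Second Part}

\subsection{The tree of quadruples}
Let $Q(v)=2\sum v_j^2-(\sum v_j)^2$ be the Descartes form. Let $S_j$ replace $v_j$ by $2\sum_{k\ne j}v_k-v_j$. The Apollonian group $\mathcal A=\langle S_1,\dots,S_4\rangle$ is a free product of four groups of order two.

The vertices of its Cayley tree are the Descartes quadruples of the packing. The vertex $\gamma$ has curvature vector $\gamma^{-1}v_0$, where $v_0$ is the root quadruple. The quadruples containing a given circle form a subtree. We call the vertex of this subtree nearest the root the \emph{birth quadruple} of the circle. A circle outside the root quadruple has the largest curvature in its birth quadruple \cite[Theorem 3.3]{GLMWY}.

The group acts on the sheet $\HH^3$ of $Q=-8$ containing $o=(1,1,1,1)$. The $S_j$ are reflections in four planes which are pairwise tangent at infinity. Put $|\gamma|=e^{d(o,\gamma o)}$, so that $|\gamma\gamma'|\le|\gamma||\gamma'|$. We need three facts.

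\emph{Size.} The largest entry of $\gamma^{-1}v_0$ is $\gg|\gamma|$. Indeed, the sum of the entries is a fixed multiple of the $Q$-inner product of $v_0$ and $\gamma o$. On the closed forward cone, the inner product with $v_0$ vanishes only along $v_0$ itself. But $v_0$ has a negative entry, while all entries of $\gamma o$ are positive. Compactness gives the claim.

\emph{Turns.} In a reduced word $\gamma=t_1\cdots t_n$, call the position $j$ a \emph{turn} if $t_j,t_{j+1},t_{j+2}$ are distinct. There is an absolute constant $C_1\ge1$ such that, at every turn,
\begin{equation}\label{eq:turn}
|\gamma|\ge C_1^{-1}\,|t_1\cdots t_j|\,|t_{j+1}\cdots t_n|.
\end{equation}
To see this, let $H(t)$ be the half-space beyond the mirror of $t$. The point $t_j\cdots t_1o$ lies in $H(t_j)$, and $t_{j+1}\cdots t_no$ lies in $t_{j+1}H(t_{j+2})$. These half-spaces have disjoint closures, even at infinity. So the geodesic between the two points passes within bounded distance of $o$, which gives \eqref{eq:turn}.

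A word without turns alternates between two letters, and we call it a \emph{run}. Since $S_jS_k$ is parabolic, a run of length $m\ge1$ has $|\gamma|\asymp m^2$.

\emph{Spin.} The map
\[
(a,b,c,d)\mapsto\begin{pmatrix}a+b&x+ia\\ x-ia&a+c\end{pmatrix},\qquad x=\frac{d-a-b-c}2,
\]
identifies the integer vectors of even sum with the Hermitian matrices over $\ZZ[i]$. It carries $-Q/4$ to the determinant. The words of even length therefore act through $\PGL_2(\ZZ[i])$; see \cite[Section 6]{St}. They are generated by the unipotent elements $S_jS_k$, so they lift to matrices $g\in\Gamma$. These satisfy $\|g\|^2\asymp|\gamma|$.

\subsection{The paths of a component}
Let $\cT$ be the set of quadruples that contain a circle of $\cK$. Tangent circles lie in a common quadruple, so $\cT$ is a subtree.

Suppose that $C$ belongs to $\cK$ or touches a member of $\cK$. Then some quadruple of $\cT$ contains $C$. So the birth quadruple of $C$ lies in $\cT$, or on the finite path from the root to $\cT$. By the estimate on size, it suffices to show that
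\[
\#\{\gamma\in\cT:|\gamma|\le X\}\ll X^{1+\eps}.
\]
Let $\cL=\{\gamma^{-1}\gamma':\gamma,\gamma'\in\cT\}$ be the set of words labelling paths in $\cT$. A consecutive subword of a word in $\cL$ is again in $\cL$. Let $\sigma\le2$ be the abscissa of convergence of $\sum_{\gamma\in\cL}|\gamma|^{-s}$. It is enough to prove that $\sigma\le1$.

Suppose that $\sigma>1$. Put $\eta=(\sigma-1)/2$, take $c\le\eta$ as in Proposition \ref{prop:expand}, and let $s=\sigma-c/2>1$. We will show that the series converges at $s$, which is a contradiction.

\subsection{Cutting paths into blocks}
Let $T$ be large. Cut $\gamma\in\cL$ at the first turn where the prefix has size at least $T$, and repeat with the rest of the word. By \eqref{eq:turn}, this gives
\[
\gamma=\beta_1\cdots\beta_k\beta,\qquad|\beta_i|\ge T,\qquad|\gamma|\ge C_1^{-k}|\beta|\prod_i|\beta_i|.
\]
Every piece belongs to the set $\cB_0$ of reduced words consisting of a word of size less than $T$ followed by a run. The sum $\sum_{\beta\in\cB_0}|\beta|^{-s}$ is finite, because $s>1/2$. Let $\cB=\{\beta\in\cB_0\cap\cL:|\beta|\ge T\}$.

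For $q$ as in Section 6, let $\cX$ be the product over $p\mid q$ of the sets of nonzero solutions of $Q(v)=0$ in $\FF_p^4$. These solutions are the Hermitian matrices of rank one over $\FF_{p^2}$. So $G_q$ acts transitively on $\cX$. Let $\Pi$ be the permutation representation of $\mathcal A$ on $\ell^2(\cX)$.

Let $E\subset\cX$ be the set of vectors having a coordinate divisible by at most $r$ of the primes $p\mid q$. Every quadruple in $\cT$ reduces to a point of $E$. A given coordinate vanishes modulo $p$ with probability $(p+1)/(p^2+1)>1/p$, independently for different $p$. Therefore
\begin{equation}\label{eq:small}
|E|/|\cX|\to0\qquad\text{as}\quad\sum_{p\mid q}\frac1p\to\infty.
\end{equation}

Consider the operator
\[
\mathcal M=\sum_{\beta\in\cB}|\beta|^{-s}\,1_E\Pi(\beta)1_E.
\]
If $\beta_1\cdots\beta_k$ labels a path in $\cT$, then some $v\in E$ has $(\beta_1\cdots\beta_i)^{-1}v\in E$ for every $i\le k$. All the matrices involved have nonnegative entries, so
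\begin{equation}\label{eq:series}
\sum_{\gamma\in\cL}|\gamma|^{-s}\le|\cX|\Big(\sum_{\beta\in\cB_0}|\beta|^{-s}\Big)\sum_{k\ge0}\big(C_1^2\|\mathcal M\|\big)^k.
\end{equation}
It remains to choose $T$ and $q$ so that $\|\mathcal M\|<C_1^{-2}$.

\subsection{Choosing the modulus}
Let $T_j=2^jT$ and $A_j=\{\beta\in\cB:T_j/2<|\beta|\le T_j\}$ for $j\ge0$. By the definition of $\sigma$, we have $|A_j|\le T_j^{\sigma+c/4}$ for all $j$ once $T$ is large.

The weights $|\beta|^{-s}$ are summable over $\cB$. So there is $J=J(T)$ such that the sets $A_j$ with $j>J$ contribute at most $C_1^{-2}/2$ to $\|\mathcal M\|$, whatever $q$ may be.

Now choose $q$. We take all its prime factors large in terms of $T_J$. By \eqref{eq:small} and Dirichlet's theorem, we may also arrange that $|E|/|\cX|\le T_J^{-c}$.

Fix $j\le J$, and split $\ell^2(\cX)$ into the constants and their orthogonal complement. On the complement, apply Proposition \ref{prop:expand} to the lifts of the even words in $A_j$. Apply it also to the lifts of $\beta S_1$ for the odd words $\beta$; this suffices because $\Pi(S_1)$ is unitary and preserves the splitting. We obtain
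\[
\Big\|\sum_{\beta\in A_j}1_E\Pi(\beta)1_E\Big\|\ll|A_j|\frac{|E|}{|\cX|}+T_j^{1+\eta}+|A_j|T_j^{-c}\ll T_j^{\sigma-3c/4}.
\]
The implied constants do not depend on $T$, $j$ or $q$. By positivity, the sets $A_j$ with $j\le J$ contribute
\[
\ll\sum_{j\ge0}T_j^{-s}\,T_j^{\sigma-3c/4}\ll T^{-c/4}
\]
to $\|\mathcal M\|$. This is less than $C_1^{-2}/2$ when $T$ is large. Then \eqref{eq:series} converges, which is the desired contradiction. Theorem \ref{thm:second} follows.\qed

\section{Afterthoughts}

The proof of the First Part uses no spectral gap for the Apollonian group. It therefore gives another route to the density-one statement of \cite{BK}, though without their power saving. It also locates the required circles within three tangencies of a single circle.

The exponent $1$ in the Second Part has a geometric meaning. The stabilizer of a circle is a Fuchsian lattice, whose critical exponent is $1$. A path in the tree of quadruples can stay among the quadruples containing one prime circle for ever, and no sieve can prevent this. Proposition \ref{prop:expand} says that any set of larger exponent is forced to mix.

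Two questions of \cite{FFH} remain close at hand. One is the size of the factor $X^{o(1)}$ in the number of circles. The other is whether the admissible primes missing from a component are finite in number. The two are related: by the Second Part, a component represents a typical prime $n$ only $n^{o(1)}$ times, while the average multiplicity in the whole packing is about $n^{0.3}$.

\end{document}
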